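\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\bfa{{\mathbf a}}\def\bfb{{\mathbf b}}
\def\grf{{\mathfrak f}}\def\grJ{{\mathfrak J}}\def\grK{{\mathfrak K}}
\def\grM{{\mathfrak M}}\def\grS{{\mathfrak S}}
\def\calA{{\mathcal A}}
\def\dbT{{\mathbb T}}\def\dbR{{\mathbb R}}\def\dbZ{{\mathbb Z}}
\def\eps{\varepsilon}
\def\le{\leqslant}\def\ge{\geqslant}
\def\d{{\,{\rm d}}}
\def\meas{\operatorname{meas}}

\begin{document}
\title{Waring's problem and the problem of Frobenius}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11P05, 11P55, 11D07, 11D72}
\keywords{Diagonal equations, Frobenius number, Hardy-Littlewood method}

\begin{abstract}
We obtain sharp bounds for the threshold beyond which a diagonal form of degree $k$ with large coefficients represents every integer. If the coefficients split into $Ck$ blocks, each defining a linear form that represents all integers beyond $H$, then the threshold is $O(H)$. In particular, for $O(k)$ pairwise coprime coefficients of size at most $A$, it is $O(A^2)$. Both the threshold and the number of variables have the best possible order of magnitude.
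\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the diagonal equation
\begin{equation}\label{1.1}
a_1x_1^k+\ldots+a_sx_s^k=n
\end{equation}
when the coefficients are allowed to grow with $n$. Given natural numbers $a_1,\ldots,a_s$, let $F_k(\bfa)$ be the least natural number such that (\ref{1.1}) is soluble in positive integers for every $n\ge F_k(\bfa)$, with $F_k(\bfa)=\infty$ if there is none. For a tuple of non-zero integers, put $F(\bfa)=F_1(|a_1|,\ldots,|a_s|)$. The determination of $F(\bfa)$ is the linear problem of Frobenius. When the $a_i$ have no common factor, a theorem of Schur (see \cite{Bra1942}) shows that
\begin{equation}\label{1.2}
\sum_{i=1}^s|a_i|\le F(\bfa)\le\min_i|a_i|\,\max_i|a_i|+\sum_{i=1}^s|a_i|.
\end{equation}
Plainly $F_k(\bfa)\ge F(\bfa)$. When all the coefficients are $1$, the finiteness of $F_k(\bfa)$ is Waring's problem, and Chow and Dietmann \cite{CD2026} have recently shown that $O(k)$ variables suffice. The dependence on the coefficients has been much less well understood. If these have size $A$, then the usual treatment of the minor arcs must recover a factor $A$ from pointwise estimates for Weyl sums. With $O(k)$ variables, this forces $n$ to exceed a power of $A$ whose exponent grows with $k$. We show here that no such loss need occur.

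\begin{theorem}\label{theorem1.1}
There is an absolute constant $C$ with the following property. Suppose that $k\ge2$ and $t\ge Ck$, and that the $s$-tuple of natural numbers $\bfa$ is partitioned into blocks $\bfb_1,\ldots,\bfb_t$, each having greatest common divisor $1$. Then
$$F_k(\bfa)\ll_{s,k}\max_{1\le j\le t}F(\bfb_j).$$
\end{theorem}

This bound is sharp for every linear form, since $F_k(\bfb,\ldots,\bfb)\ge F(\bfb)$. The choice $\bfb_j=(1)$ shows that more than $k$ blocks are needed.

No partition is required for an analogue of Schur's theorem. We say that $\bfa$ is {\it $t$-primitive} when, for each prime $p$, at least $t$ of the $a_i$ are not divisible by $p$. We order the coefficients henceforth so that $0<|a_1|\le\ldots\le|a_s|$.

\begin{theorem}\label{theorem1.2}
Suppose that $k\ge2$ and $t\ge Ck$, and let $\bfa$ be a $t$-primitive tuple of natural numbers. Then $F_k(\bfa)\ll_{s,k}a_ta_s$.
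\end{theorem}

\begin{corollary}\label{corollary1.3}
Suppose that $s\ge Ck+1$, and that $a_1,\ldots,a_s$ are pairwise coprime natural numbers not exceeding $A$. Then $F_k(\bfa)\ll_{s,k}A^2$.
\end{corollary}

Examples in \S8 show that neither of these bounds can be improved, and that Theorem \ref{theorem1.2} fails for $t<k$, however large $s$ may be.

In order to state our remaining conclusions, we say that $H$ is {\it $t$-admissible} for $\bfa$ when one of the following holds:
\begin{enumerate}
\item[(I)] $\bfa$ has a partition into $t$ blocks $\bfb_j$, each satisfying $F(\bfb_j)\le H$;
\item[(II)] $\bfa$ is $2t$-primitive and $|a_{2t}a_s|\le H$.
\end{enumerate}

\begin{theorem}\label{theorem1.4}
Suppose that $k\ge2$ and $t\ge Ck$, that $H$ is $t$-admissible for $\bfa$, and that the $a_i$ are not all of the same sign. Then for every integer $n$, the equation (\ref{1.1}) has a solution in positive integers with
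$$|a_1|x_1^k+\ldots+|a_s|x_s^k\ll_{s,k}|n|+H.$$
\end{theorem}

Thus an indefinite form with $O(k)$ pairwise coprime coefficients, all of order $A$, has a non-trivial zero of size $O(A^{1/k})$. For quadratic forms, small zeros and representation thresholds have a long history (see \cite{Cas1955} and \cite{BD2008}). In higher degree, most work has addressed the case $n=0$. Pitman \cite{Pit1971}, with a number of variables of order $k^2\log k$, bounded the least zero in terms of a power of $|a_1\ldots a_s|$. Schmidt \cite{Sch1979} obtained zeros of size $A^{1/k+\eps}$ with no coprimality hypothesis, provided that the number of coefficients of each sign is sufficiently large in terms of $k$ and $\eps$. Br\"udern and Dietmann \cite{BD2014} found small zeros with $O(k)$ variables for almost all choices of coefficients.

With more variables, the expected asymptotic formula holds as soon as $n$ is large compared with $H$. Let $R(n;\bfa)$ be the number of solutions of (\ref{1.1}) in positive integers, and write
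$$\grS(n;\bfa)=\sum_{q=1}^\infty\sum_{\substack{b=1\\(b,q)=1}}^qe(-nb/q)\prod_{i=1}^sq^{-1}S(q,a_ib),\qquad S(q,b)=\sum_{x=1}^qe(bx^k/q),$$
where $e(z)=e^{2\pi iz}$.

\begin{theorem}\label{theorem1.5}
Suppose that $k\ge2$ and $t\ge k^2+k+3$, and that $H$ is $t$-admissible for the tuple of natural numbers $\bfa$. Then $1\ll_{s,k}\grS(n;\bfa)\ll_{s,k}1$, and as $n/H\to\infty$ one has, uniformly in $\bfa$,
$$R(n;\bfa)\sim\frac{\Gamma(1+1/k)^s}{\Gamma(s/k)}\,\frac{\grS(n;\bfa)\,n^{s/k-1}}{(a_1\ldots a_s)^{1/k}}.$$
\end{theorem}

The argument applies also to prime variables. Theorem \ref{theorem8.1} gives the best possible bound in Baker's problem on small prime solutions of linear equations, for five pairwise coprime coefficients.

The principle behind the proofs is that, once $n$ exceeds $H$, a point $\alpha$ is determined to within $O(1/n)$ by the approximate positions of a few of the points $a_i\alpha$ modulo $1$. The missing factor $A$ can then be recovered from mean values alone, and only a qualitative pointwise estimate is needed. Under hypothesis (I), each block determines $\alpha$. Under hypothesis (II), one coefficient determines $\alpha$ up to a residue class, and the remaining coefficients supply congruence information about this class at different primes.

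We make no attempt to optimise $C$. The mean value estimate of \S6 is obtained by adapting the argument of \cite{CD2026} to ordinary smooth Weyl sums, and we claim no novelty for the method of that section. Good numerical constants in Waring's problem itself may be found in \cite{DW2026}. Our results leave open the case of coefficients almost all of which share a prime factor, where the threshold can be larger than the linear problem predicts.

\section{Regular families of exponential sums}
We write $\dbT=\dbR/\dbZ$, and $\|\alpha\|$ for the distance from $\alpha$ to the nearest integer. Statements involving $\eps$ are asserted for every sufficiently small $\eps>0$. Implicit constants may depend on $s$, $k$, $\eps$ and the family of exponential sums under discussion, but never on $\bfa$ or $n$. Put
$$\grM_L(Q)=\{\alpha\in\dbT:\text{$\|q\alpha\|\le Q/L$ for some natural number $q\le Q$}\}$$
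and
$$I(\theta)=\int_0^1e(\theta\gamma^k)\d\gamma,$$
so that $I(\theta)\ll(1+|\theta|)^{-1/k}$.

Suppose that for each real number $L\ge1$ we are given a sum
$$f_L(\alpha)=\sum_{1\le m\le L}w_L(m)e(\alpha m),$$
with $w_L(m)\ge0$. We call this family {\it regular with exponent $r$}, where $r\ge2$, when the following conditions hold.
\begin{enumerate}
\item[(A)] One has $f_L(0)\ll1$ and $\int_\dbT|f_L(\alpha)|^r\d\alpha\ll L^{-1}$.
\item[(B)] For each $\delta>0$ there is a number $Q\ge1$ such that, for all large $L$, one has $|f_L(\alpha)|\le\delta$ whenever $\alpha\notin\grM_L(Q)$.
\item[(C)] There is a function $\sigma$ on $\mathbb Q/\dbZ$ such that, for each fixed rational number $b/q$, one has $f_L(b/q+\theta/L)\to\sigma(b/q)I(\theta)$ as $L\to\infty$, uniformly for bounded $\theta$.
\end{enumerate}
In \S\S3--5 we fix such a family. Given $\bfa$ and $N\ge|a_s|$, we write
\begin{equation}\label{2.1}
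L_i=N/|a_i|\quad\text{and}\quad\grf_i(\alpha)=f_{L_i}(a_i\alpha)\quad(1\le i\le s).
\end{equation}

We use condition (A) in a discrete form, obtained by Gallagher's argument for the large sieve.

\begin{lemma}\label{lemma2.1}
Let $\dbT$ be divided into $K$ arcs $J$ of equal length. Then
$$\sum_J\sup_{\alpha\in J}|f_L(\alpha)|^r\ll1+K/L.$$
\end{lemma}

\begin{proof}
For each arc $J$, one has
$$\sup_J|f_L|^r\le K\int_J|f_L|^r+r\int_J|f_L|^{r-1}|f_L'|.$$
Sum over $J$, and apply H\"older's inequality together with Bernstein's inequality $\|f_L'\|_r\le2\pi L\|f_L\|_r$. The result is $O((K+L)\|f_L\|_r^r)$, and the lemma follows from (A).
\end{proof}

\section{The block estimate}
We begin by translating the solubility of the linear problem into a statement about Diophantine approximation.

\begin{lemma}\label{lemma3.1}
Suppose that $N\ge4F(\bfb)$, and that $\|b_i\alpha\|\le|b_i|/(8N)$ for every entry $b_i$ of $\bfb$. Then $\|\alpha\|\le1/N$.
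\end{lemma}

\begin{proof}
Write $F=F(\bfb)$. Each integer $m$ with $F\le m\le N$ has the shape $\sum|b_i|z_i$ with $z_i\ge1$, whence $\|m\alpha\|\le m/(8N)\le1/8$. By taking differences, we see that $\|h\alpha\|\le1/4$ for $1\le h\le N-F$. In particular $\|\alpha\|\le1/4$. If $\|\alpha\|\ne0$, let $h$ be the least integer with $h\|\alpha\|>1/4$. Then $h\|\alpha\|\le1/2$, so that $\|h\alpha\|>1/4$ and $h>N-F$. Consequently $h-1\ge N/2$, and the inequality $(h-1)\|\alpha\|\le1/4$ completes the proof.
\end{proof}

\begin{lemma}\label{lemma3.2}
Let $\bfb=(a_i)_{i\in\mathcal I}$ be a subtuple of $\bfa$, and suppose that $N\ge4F(\bfb)$. Then
$$\int_\dbT\prod_{i\in\mathcal I}|\grf_i(\alpha)|^r\d\alpha\ll N^{-1}.$$
\end{lemma}

\begin{proof}
For each $i\in\mathcal I$, divide $\dbT$ into $\lceil8L_i\rceil$ equal arcs, and select one of them, say $J_i$. If $a_i\alpha$ and $a_i\alpha'$ both lie in $J_i$ for every $i\in\mathcal I$, then Lemma \ref{lemma3.1} gives $\|\alpha-\alpha'\|\le1/N$. The set of $\alpha$ corresponding to any one selection of arcs therefore has measure at most $2/N$. On summing over all selections, we bound the integral by
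$$\frac2N\prod_{i\in\mathcal I}\sum_{J_i}\sup_{J_i}|f_{L_i}|^r.$$
Each factor in the product is $O(1)$, by Lemma \ref{lemma2.1}.
\end{proof}

\section{The congruencing step}
A $t$-primitive tuple need not contain many disjoint blocks with greatest common divisor $1$. We therefore combine the information supplied by the coefficients one prime at a time. The tool for this is a discrete form of the inequality of Finner \cite{Fin1992}.

\begin{lemma}\label{lemma4.1}
Let $m_1,\ldots,m_s$ be divisors of $m$ with $(m_i,m/m_i)=1$. Suppose that each prime divisor of $m$ divides at least $u$ of them, where $u$ is a natural number. Then for non-negative functions $G_i$ on $\dbZ/m_i\dbZ$, one has
$$\sum_{b\bmod m}\prod_{i=1}^sG_i(b)^{1/u}\le\prod_{i=1}^s\Bigl(\sum_{c\bmod m_i}G_i(c)\Bigr)^{1/u}.$$
\end{lemma}

\begin{proof}
When $l\ge u$, non-negative sequences $g_1,\ldots,g_l$ satisfy
$$\sum_c\prod_{i=1}^lg_i(c)^{1/u}\le\prod_{i=1}^l\Bigl(\sum_cg_i(c)\Bigr)^{1/u}.$$
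To see this, bound $l-u$ of the terms $g_i(c)$ by their sums, and apply H\"older's inequality to the rest. Now let $p^h\|m$. By the Chinese Remainder Theorem, we may sum first over $b$ modulo $p^h$, applying this inequality to the factors with $p|m_i$. What remains is a sum of the original type with modulus $m/p^h$. The lemma follows by induction on the number of prime divisors of $m$.
\end{proof}

\begin{lemma}\label{lemma4.2}
Suppose that $\bfa$ is $u$-primitive, and that $N\ge|a_ja_s|$ for some index $j$. Then
$$\int_\dbT|\grf_j(\alpha)|^r\prod_{i=1}^s|\grf_i(\alpha)|^{r/u}\d\alpha\ll N^{-1}.$$
\end{lemma}

\begin{proof}
Put $m=|a_j|$. Since $\grf_j$ has period $1/m$, the integral is equal to
\begin{equation}\label{4.1}
\frac1m\int_\dbT|\grf_j(\alpha)|^r\sum_{b\bmod m}\prod_{i=1}^s|\grf_i(\alpha+b/m)|^{r/u}\d\alpha.
\end{equation}
Fix $\alpha$. Let $m_i$ be the largest divisor of $m$ coprime to $a_i$, and define
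$$G_i(c)=\max_{b\equiv c\ (\mathrm{mod}\ m_i)}|\grf_i(\alpha+b/m)|^r.$$
If $b\not\equiv b'\pmod{m_i}$, then $a_ib\not\equiv a_ib'\pmod m$. Since $m\le L_i$, Lemma \ref{lemma2.1} therefore gives
$$\sum_{c\bmod m_i}G_i(c)\le\sum_{l\bmod m}|f_{L_i}(a_i\alpha+l/m)|^r\ll1.$$
Each prime divisor of $m$ divides at least $u$ of the $m_i$, so Lemma \ref{lemma4.1} shows that the sum over $b$ in (\ref{4.1}) is $O(1)$. Finally, condition (A) yields $\int_\dbT|\grf_j|^r\ll m/N$.
\end{proof}

We may now treat the two kinds of admissibility together.

\begin{lemma}\label{lemma4.3}
Suppose that $H$ is $t$-admissible for $\bfa$. Then $\bfa$ is $t$-primitive and $F(\bfa)\ll H$. Moreover, when $N\ge4H$, one has
\begin{equation}\label{4.2}
\int_\dbT\prod_{i=1}^s|\grf_i(\alpha)|^{r/t}\d\alpha\ll N^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
In case (I), every block contains a coefficient not divisible by any given prime. Also $|a_i|\le H$ for each $i$, so that $F(\bfa)\le F(\bfb_1)+sH$. The bound (\ref{4.2}) follows by applying H\"older's inequality, and then Lemma \ref{lemma3.2} to each of the $t$ blocks.

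In case (II), primitivity is clear, and the bound on $F(\bfa)$ follows from (\ref{1.2}). Put $u=2t$. Since $\grf_i\ll1$, we have
$$\prod_{i=1}^s|\grf_i|^{2r/u}\ll\prod_{j=1}^u\Bigl(|\grf_j|^r\prod_{i=1}^s|\grf_i|^{r/u}\Bigr)^{1/u},$$
and (\ref{4.2}) follows from H\"older's inequality and Lemma \ref{lemma4.2}.
\end{proof}

\section{The application of the circle method}
Let $\epsilon_i$ be the sign of $a_i$, and define
$$\grS_\sigma=\sum_{q=1}^\infty\sum_{\substack{b=1\\(b,q)=1}}^qe(-nb/q)\prod_{i=1}^s\sigma(a_ib/q),\qquad\grJ(\nu)=\int_\dbR e(-\nu\theta)\prod_{i=1}^sI(\epsilon_i\theta)\d\theta.$$

\begin{lemma}\label{lemma5.1}
Suppose that $s>k$, and that $\sigma(b/q)\ll q^{-\kappa}$ whenever $(b,q)=1$. Let $\bfa$ be $t$-primitive, where $\kappa t>2$. Suppose further that, for a fixed number $\omega$ with $0<\omega<1$, one has
\begin{equation}\label{5.1}
\int_\dbT\prod_{i=1}^s|\grf_i(\alpha)|^\omega\d\alpha\ll N^{-1}.
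\end{equation}
Then $\grS_\sigma\ll1$, and as $N/F(\bfa)\to\infty$ one has, uniformly in $\bfa$ and $n$,
\begin{equation}\label{5.2}
N\int_\dbT e(-n\alpha)\prod_{i=1}^s\grf_i(\alpha)\d\alpha=\grS_\sigma\grJ(n/N)+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Primitivity implies that $q^t$ divides $\prod_iq/(q,a_i)$. Hence
\begin{equation}\label{5.3}
\prod_{i=1}^s\sigma(a_ib/q)\ll q^{-\kappa t}\quad\text{when $(b,q)=1$}.
\end{equation}
Thus $\grS_\sigma$ converges absolutely and uniformly, and so does $\grJ(\nu)$, since $s>k$. Note also that $L_i\ge N/F(\bfa)$, so that every $L_i$ tends to infinity.

Fix $\delta>0$, and take $Q$ as in condition (B). Choose $Q_1\ge8Q^s$ so large that the terms of $\grS_\sigma$ with $q>Q_1$, and the part of $\grJ(\nu)$ with $|\theta|>Q_1$, each contribute at most $\delta$. Let $\grK$ be the union of the arcs $|\alpha-b/q|\le Q_1/N$ with $q\le Q_1$ and $(b,q)=1$. These are disjoint when $N$ is large. If $\alpha=b/q+\theta/N$, then $a_i\alpha=a_ib/q+\epsilon_i\theta/L_i$. Only boundedly many fractions $a_ib/q$ occur modulo $1$, so condition (C) shows that $\grK$ contributes
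$$\grS_\sigma\grJ(n/N)+O(\delta)+o(1)$$
to the left hand side of (\ref{5.2}).

Suppose next that $a_i\alpha\in\grM_{L_i}(Q)$ for every $i$. Then there are natural numbers $q_i\le Q$ with $\|q_ia_i\alpha\|\le Q|a_i|/N$. With $q=q_1\ldots q_s$, we obtain
$$\|a_iq\alpha\|\le Q^s|a_i|/N\quad(1\le i\le s).$$
Once $N\ge32Q^sF(\bfa)$, we may apply Lemma \ref{lemma3.1} with $N/(8Q^s)$ in place of $N$. This gives $\|q\alpha\|\le8Q^s/N$, and so $\alpha\in\grK$.

It follows that whenever $\alpha\notin\grK$, one has $|\grf_i(\alpha)|\le\delta$ for some $i$. In this situation
$$\prod_{i=1}^s|\grf_i(\alpha)|\ll\delta^{1-\omega}\prod_{i=1}^s|\grf_i(\alpha)|^\omega.$$
By (\ref{5.1}), the complement of $\grK$ therefore contributes $O(\delta^{1-\omega})$. Since $\delta$ is arbitrary, the lemma follows.
\end{proof}

By Fourier inversion, $\grJ$ is the continuous probability density of $\sum\epsilon_i\gamma_i^k$, where the $\gamma_i$ are independent and uniform on $[0,1]$. Each $\gamma_i^k$ has density at least $1/k$ on $(0,1)$. Hence
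\begin{equation}\label{5.4}
\grJ(\nu)\gg1\quad(|\nu|\le1/2)
\end{equation}
when both signs occur. When all the signs are positive, Dirichlet's integral gives
\begin{equation}\label{5.5}
\grJ(1)=\Gamma(1+1/k)^s/\Gamma(s/k).
\end{equation}

\section{Large values of smooth Weyl sums}
Our aim in this section is to construct a regular family, supported on $k$th powers, with exponent $O(k)$. We follow the factors and fibres argument of Chow and Dietmann \cite[\S\S3--5]{CD2026}. They work with a special set of integers, whereas we need all of (A), (B) and (C) for a single sum, and so we give the details for ordinary smooth numbers. Throughout this section $k$ is sufficiently large.

\begin{lemma}\label{lemma6.1}
Suppose that $1\le u\le\log k$ and $m\le Y^{u/k}$, and that $q|m^k$ and $(b,q)=1$. Then
$$\sum_{\substack{x\le Y\\(x,m)=1}}e(bx^k/q)\ll Y^{1+\eps}\bigl(q^{-1/2}+Y^{-1/(400u^2)}\bigr).$$
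\end{lemma}

\begin{proof}
Suppose first that $q\le Y^{1/2}$. Let $m_1$ be the product of the primes dividing $m$ but not $q$. The summand has period $qm_1\le Y^{2/3}$, and by \cite[Lemma 8.5]{Hua1965} its sum over a period is $O(m_1q^{1/2+\eps})$. The desired estimate follows.

Otherwise $q=Y^U$ with $1/2<U\le u$. Put $D=\lceil4U\rceil$, so that $3\le D\le5u<k$. With $e_p$ the exponent of $p$ in $q$, define
$$h=\prod_{p|m}p^{\lfloor e_p/(D+1/2)\rfloor+1}\quad\text{and}\quad q'=q/(q,h^D).$$
Then $q|h^{D+1}$ and $h\le mY^{1/4}\le Y^{1/3}$. A comparison of exponents shows that
$$m^{-D}q^{1/(2D+1)}\le q'\le q^{1/(2D+1)}.$$
Since $1/14<U/(2D+1)<1/8$ and $m^D\le Y^{5u^2/k}$, we have $Y^{1/15}\le q'\le Y^{1/8}$.

Split the sum into progressions $x=x_0+hy$ with $(x_0,m)=1$, each having $X\asymp Y/h$ terms. Modulo $1$, the phase is a polynomial of degree $D$ in $y$, with leading coefficient $b\binom kDx_0^{k-D}h^D/q$. In lowest terms this has denominator of order $q'$. The form of Weyl's inequality that follows from Vinogradov's mean value theorem (see \cite[Theorem 5]{Bou2017}) bounds the sum over $y$ by
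$$O\Bigl(X^{1+\eps}\bigl(1/q'+1/X+q'/X^D\bigr)^{1/(D(D-1))}\Bigr)=O\bigl(XY^{\eps-1/(375u^2)}\bigr).$$
Summation over $x_0$ completes the proof.
\end{proof}

Next we apply the Hal\'asz--Montgomery method on a fibre of the map $\alpha\mapsto m^k\alpha$.

\begin{lemma}\label{lemma6.2}
Suppose that $Y$ is large, that $1\le u\le\log k$ and $m\le Y^{u/k}$, and that $1\le V\le Y^{1/(1000u^2)}$. Let $|c_x|\le1$. Then for each $\beta\in\dbT$, there are $O(Y^\eps V^6)$ points $\alpha\in\dbT$ with
$$m^k\alpha=\beta\quad\text{and}\quad\Bigl|\sum_{\substack{x\le Y\\(x,m)=1}}c_xe(\alpha x^k)\Bigr|\ge Y/V.$$
\end{lemma}

\begin{proof}
Let $E$ be the set in question. Sum over $\alpha\in E$ with suitable unimodular weights, and apply Cauchy's inequality in $x$. This gives
$$|E|^2Y/V^2\le\sum_{\alpha,\alpha'\in E}\Bigl|\sum_{\substack{x\le Y\\(x,m)=1}}e((\alpha-\alpha')x^k)\Bigr|.$$
Each difference $\alpha-\alpha'$ is a reduced fraction $b/q$ with $q|m^k$. When $q>V^4Y^{4\eps}$, Lemma \ref{lemma6.1} bounds the inner sum by $Y/(2V^2)$. By the divisor estimate, there are $O(V^4Y^{5\eps})$ other fractions, and for these we use the trivial bound $Y$. Thus $|E|^2/V^2\ll|E|V^4Y^{5\eps}$, and the lemma follows.
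\end{proof}

Let $P$ be large and let $R\le P^{k^{-5}}$. Write $\calA(Y,R)$ for the set of natural numbers up to $Y$ with no prime factor exceeding $R$. By a {\it smooth sum of length $Y$} we mean any sum
$$g(\alpha)=\sum_{x\in\calA(Y,R)}c_xe(\alpha x^k)\quad(|c_x|\le1).$$
Put $B=10^4$. For $0\le y\le1$ and $v\ge k^{-3}$, write $z=\max\{1,y/v\}$ and
$$\Phi(y,v)=Bkv\Bigl(3+\frac{\log z}{\log k}-z^{-1/2}\Bigr).$$
This function is continuous, and non-decreasing in $y$. Since $1\le z\le k^3$, one has
\begin{equation}\label{6.1}
2Bkv\le\Phi\le6Bkv\quad\text{and}\quad Bk\le\partial\Phi/\partial v\le6Bk\quad(y\ne v),
\end{equation}
and
\begin{equation}\label{6.2}
y\,\frac{\partial\Phi}{\partial y}=Bkv\Bigl(\frac1{\log k}+\frac1{2\sqrt z}\Bigr)\quad(y>v).
\end{equation}

\begin{lemma}\label{lemma6.3}
Suppose that $0\le y\le1$ and $v\ge k^{-3}$, and put $Y=P^y$ and $W=P^{v-k^{-3}}$. Then for every smooth sum $g$ of length $Y$, one has
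$$\meas\{\alpha\in\dbT:|g(\alpha)|\ge Y/W\}\ll Y^{-k}P^{\Phi(y,v)}.$$
\end{lemma}

\begin{proof}
Denote the set by $E$. When $y\le Bv$ the bound is trivial, by (\ref{6.1}). We therefore suppose that $z=y/v>B$, and argue by induction on $\lfloor k^4y\rfloor$. There are at most $k^4$ steps, so the implicit constant may increase at each of them. Put
$$u=\min\{\log k,\sqrt z/100\},\quad M=Y^{u/(4k)},\quad V=P^v,\quad\zeta=k^{-6},\quad Z=P^\zeta.$$
Then $u\ge1$, $M\ge P^{k^{-4}}\ge R$ and $WZ^2\le V\le Y^{1/B}$.

Each $x\in\calA(Y,R)$ with $x>M$ has a divisor $m$ in $(M,MR]$. Sorting the terms according to the least such divisor, we obtain
$$|g(\alpha)|\le M+\sum_{M<m\le MR}|h_m(m^k\alpha)|,$$
where $h_m$ is a smooth sum of length $Y/m$. Let $E_m$ be the set of $\alpha$ with $|h_m(m^k\alpha)|\ge Y/(mWZ)$. We have $M\le Y/(2W)$ and $|h_m|\le Y/m$, while $\sum m^{-1}\le\log P\le Z/4$. Hence every $\alpha\in E$ satisfies
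$$\sum_{\substack{M<m\le MR\\\alpha\in E_m}}m^{-1}\ge1/(4W).$$
On integrating over $E$, we find an integer $m$, with $M<m\le M^2$, for which $\meas(E)\le WZ\meas(E\cap E_m)$.

Now sort the terms of $g$ according to the value $d$ of $(x,m)$. This gives $g(\alpha)=\sum_{d|m}g_d(d^k\alpha)$, where $g_d$ is a smooth sum of length $Y/d$ supported on integers coprime to $m/d$. Let $E'_d$ be the set of $\alpha$ with $|g_d(d^k\alpha)|\ge Y/(WZ)$. Since $m$ has at most $Z$ divisors, these sets cover $E$. Thus, for some $d|m$, one has
\begin{equation}\label{6.3}
\meas(E)\le V\meas(E_m\cap E'_d).
\end{equation}

Suppose first that $d^k\le V$. Then $Y/d\ge Y^{1/2}$, and so
$$m/d\le(Y/d)^{u/k}\quad\text{and}\quad V\le(Y/d)^{1/(1000u^2)}.$$
Lemma \ref{lemma6.2} therefore applies to $g_d$, with $Y/d$ and $m/d$ in place of $Y$ and $m$. It shows that each fibre $\{\alpha:m^k\alpha=\beta\}$ contains $O(d^kZV^6)$ points of $E'_d$. The set $E_m$ is a union of such fibres, each having $m^k$ points. Put $y'=y(1-u/(4k))$. By (\ref{6.3}), and the inductive hypothesis applied to $h_m$, we deduce that
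$$\meas(E)\ll ZV^8m^{-k}(Y/m)^{-k}P^{\Phi(y',v+\zeta)}\le Y^{-k}P^{\Phi(y',v)+9v}.$$
Here we have used (\ref{6.1}) and the bound $(6Bk+1)\zeta\le v$. But (\ref{6.2}) gives
$$\Phi(y,v)-\Phi(y',v)\ge\frac{Bv}4\Bigl(\frac u{\log k}+\frac u{2\sqrt z}\Bigr)\ge\frac{Bv}{800}>9v,$$
and the required estimate follows in this case.

Suppose instead that $d^k>V$, and write $d=P^\delta$, so that $\delta>v/k\ge k^{-4}$. If $v+\zeta-\delta<k^{-3}$, then $WZ<d$ and $E'_d$ is empty. Otherwise we apply the inductive hypothesis to $g_d$, and infer from (\ref{6.3}) and (\ref{6.1}) that
$$\meas(E)\ll V(Y/d)^{-k}P^{\Phi(y,v+\zeta-\delta)}\le Y^{-k}P^{\Phi(y,v)+2k\delta-Bk\delta/2}.$$
This completes the inductive step.
\end{proof}

Fix $\eta>0$, sufficiently small in terms of $k$. With $P=L^{1/k}$, define
\begin{equation}\label{6.4}
f_L(\alpha)=P^{-1}\sum_{x\in\calA(P,P^\eta)}e(\alpha x^k).
\end{equation}
We require three facts from the work of Br\"udern and Wooley, which we quote from \cite[Lemma 6.1]{CD2026}. First, one has
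\begin{equation}\label{6.5}
f_L(\alpha)\ll P^{-1/(k(\log k+9))}\quad(\alpha\notin\grM_L(P)).
\end{equation}
Second, there is a number $\tau>0$ such that
\begin{equation}\label{6.6}
\int_{\grM_L(P)\setminus\grM_L(Q)}|f_L(\alpha)|^{2k}\d\alpha\ll L^{-1}Q^{-\tau}\quad(1\le Q\le P).
\end{equation}
Third, condition (C) holds with $\sigma(b/q)=c_\eta q^{-1}S(q,b)$, for a constant $c_\eta>0$.

\begin{lemma}\label{lemma6.4}
The family (\ref{6.4}) is regular with exponent $r=7Bk$.
\end{lemma}

\begin{proof}
By Lemma \ref{lemma6.3} with $y=1$, together with (\ref{6.1}), one has
$$\meas\{\alpha:|f_L(\alpha)|\ge1/W\}\ll L^{-1}P^{6B/k^2}W^{6Bk}\quad(W\ge1).$$
Hence $\int_\dbT|f_L|^{6Bk+1}\ll L^{-1}P^{6B/k^2}$. Outside $\grM_L(P)$, we apply (\ref{6.5}) to $k$ further factors, saving $P^{1/(\log k+9)}$. Since $k$ is large and $|f_L|\le1$, we conclude with the aid of (\ref{6.6}) that
\begin{equation}\label{6.7}
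\int_{\dbT\setminus\grM_L(Q)}|f_L(\alpha)|^r\d\alpha\ll L^{-1}(Q^{-\tau}+P^{-1/k})\quad(1\le Q\le P).
\end{equation}
The set $\grM_L(1)$ has measure at most $2/L$, so (A) follows.

Suppose finally that $|f_L(\alpha_0)|>\delta$ and $\alpha_0\notin\grM_L(2Q)$. The interval of radius $\delta/(4\pi L)$ about $\alpha_0$ does not meet $\grM_L(Q)$. Since $|f_L'|\le2\pi L$, one has $|f_L|\ge\delta/2$ on this interval. Thus (\ref{6.7}) gives $\delta^{r+1}\ll Q^{-\tau}+P^{-1/k}$. This is false when $Q$ and $L$ are large in terms of $\delta$, which proves (B).
\end{proof}

\section{Sums of powers}
For small $k$, and for the asymptotic formula, we use the classical Weyl sum.

\begin{lemma}\label{lemma7.1}
Let $k\ge2$ and $P=L^{1/k}$. The family $f_L(\alpha)=P^{-1}\sum_{x\le P}e(\alpha x^k)$ is regular with exponent $r=k^2+k+1$, and $\sigma(b/q)=q^{-1}S(q,b)$.
\end{lemma}

\begin{proof}
By the main conjecture in Vinogradov's mean value theorem, proved in \cite{BDG2016} and \cite{Woo2019}, the system $\sum_{i=1}^l(x_i^j-y_i^j)=0$ $(1\le j\le k)$, with $l=k(k+1)/2$, has $O(P^{l+\eps})$ solutions with variables in $[1,P]$. The same bound holds for any right hand sides. Summing over those of the first $k-1$ equations, we obtain $\int_\dbT|f_L|^{k(k+1)}\ll L^{\eps-1}$. Outside $\grM_L(P^{1/2})$, Weyl's inequality \cite[Lemma 2.4]{Vau1997} gives $f_L(\alpha)\ll P^{\eps-2^{-k}}$. On the arc of $\grM_L(P^{1/2})$ about $b/q$, it follows from \cite[Theorems 4.1 and 4.2]{Vau1997} that
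$$f_L(\alpha)\ll(q+L|q\alpha-b|)^{-1/k}.$$
These estimates yield (A), since $r>2k$, and also (B). Condition (C) follows by dividing the sum into progressions modulo $q$.
\end{proof}

\begin{lemma}\label{lemma7.2}
Suppose that $k\ge2$, and that $\bfa$ is $t$-primitive with $t\ge4k+1$. Then $1\ll\grS(n;\bfa)\ll1$ for every integer $n$.
\end{lemma}

\begin{proof}
By \cite[Theorem 4.2]{Vau1997}, the estimate (\ref{5.3}) holds with $\kappa=1/k$. The $q$th term of $\grS(n;\bfa)$ is therefore $O(q^{-3})$. Hence $\grS(n;\bfa)=\prod_p\chi_p$, where $\chi_p=1+O(p^{-3})$. As usual,
$$\chi_p=\lim_{h\to\infty}p^{h(1-s)}M(p^h),$$
where $M(p^h)$ counts the solutions of (\ref{1.1}) modulo $p^h$. It remains to bound $\chi_p$ from below in terms of $p$, $s$ and $k$.

Let $p^l\|k$, and put $\gamma=l+1$ when $p$ is odd, and $\gamma=l+2$ when $p=2$. At least $p^\gamma/(4k)$ reduced residues modulo $p^\gamma$ are $k$th powers. Select $4k+1$ coefficients not divisible by $p$. Set the variable attached to one of them equal to $1$, and set the unselected variables equal to $0$. By the Cauchy--Davenport--Chowla theorem \cite[Lemma 2.14]{Vau1997}, the remaining $4k$ terms represent every class modulo $p^\gamma$. Thus (\ref{1.1}) has a solution modulo $p^\gamma$ with $p\nmid a_ix_i$ for some $i$. A reduced $k$th power residue modulo $p^\gamma$ is a $k$th power modulo every higher power of $p$, so the other $s-1$ variables may be lifted arbitrarily. Hence $\chi_p\ge p^{-\gamma(s-1)}$.
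\end{proof}

\begin{proof}[The proof of Theorem \ref{theorem1.5}]
Use the family of Lemma \ref{lemma7.1}, with $N=n$. Since $t>r$ and $t\ge4k+1$, Lemma \ref{lemma4.3} verifies the hypotheses of Lemma \ref{lemma5.1}, with $\omega=r/t$ and $\kappa=1/k$. By orthogonality, the integral in (\ref{5.2}) is equal to $R(n;\bfa)\prod_i(n/a_i)^{-1/k}$. The theorem follows from (\ref{5.2}), (\ref{5.5}) and Lemma \ref{lemma7.2}.
\end{proof}

\begin{proof}[The proof of Theorems \ref{theorem1.1}, \ref{theorem1.2} and \ref{theorem1.4}]
Use Lemma \ref{lemma6.4} when $k$ is large, and Lemma \ref{lemma7.1} otherwise. For every $k\ge2$, we obtain a regular family supported on positive $k$th powers, with exponent $r<C_0k$, where $C_0\ge5$ is an absolute constant. The associated series $\grS_\sigma$ is a fixed positive multiple of $\grS(n;\bfa)$.

Suppose that $H$ is $t$-admissible for $\bfa$, with $t\ge C_0k$. Then Lemmata \ref{lemma4.3}, \ref{lemma5.1} and \ref{lemma7.2} show that (\ref{5.2}) holds as $N/H\to\infty$, with $\grS_\sigma\gg1$. When the coefficients are positive, take $N=n$. By (\ref{5.5}), the integral in (\ref{5.2}) is positive once $n/H$ exceeds a number depending only on $s$ and $k$. Hence $F_k(\bfa)\ll H$. Case (I) gives Theorem \ref{theorem1.1}. Case (II), with $\lfloor t/2\rfloor$ in place of $t$, gives Theorem \ref{theorem1.2} on taking $C=3C_0$.

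When both signs occur, take $N$ to be a sufficiently large constant multiple of $|n|+H$. By (\ref{5.4}), the integral is again positive. Hence (\ref{1.1}) has a solution in positive integers with $|a_i|x_i^k\le N$ for each $i$, which proves Theorem \ref{theorem1.4}.
\end{proof}

Corollary \ref{corollary1.3} follows from Theorem \ref{theorem1.2}, because $s$ pairwise coprime integers form an $(s-1)$-primitive tuple.

\section{Prime variables, and some examples}
Baker \cite{Bak1967} initiated the study of small prime solutions of linear equations. For three variables, Liu and Tsang \cite{LT1989} showed that the least solution is bounded by a fixed power of the largest coefficient. Their theorem contains that of Linnik, and the exponent is correspondingly large. With five variables, our method delivers the correct exponent.

\begin{theorem}\label{theorem8.1}
Suppose either that $H$ is $3$-admissible for $\bfa$, or that $s=5$, the $a_i$ are pairwise coprime and $H=|a_4a_5|$. Let $n\equiv a_1+\ldots+a_s\pmod2$. Then there is a number $K=K(s)$ such that the equation
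$$a_1p_1+\ldots+a_sp_s=n$$
is soluble in primes when the $a_i$ are positive and $n\ge KH$. When the $a_i$ are not all of the same sign, it is soluble with $\sum|a_i|p_i\le K(|n|+H)$.
\end{theorem}

\begin{proof}
Take $k=1$ and $f_L(\alpha)=L^{-1}\sum_{p\le L}(\log p)e(\alpha p)$, and put $Q_0=(\log L)^{20}$. By \cite[Theorem 3.1 and Lemma 3.1]{Vau1997}, one has $f_L(\alpha)\ll(\log L)^{-6}$ outside $\grM_L(Q_0)$, while on $\grM_L(Q_0)$ one has
$$f_L(b/q+\theta/L)=\frac{\mu(q)}{\varphi(q)}I(\theta)+O\bigl(\exp(-c\sqrt{\log L})\bigr)$$
for some $c>0$. Since $\int_\dbT|f_L|^2\ll L^{-1}\log L$, this family is regular with exponent $r=9/4$. Moreover $\sigma(b/q)=\mu(q)/\varphi(q)\ll q^{-3/4}$.

In both cases $\bfa$ is $3$-primitive and $F(\bfa)\ll H$. In the first case, Lemma \ref{lemma4.3} gives (\ref{5.1}) with $\omega=3/4$. In the second, we have $F(a_i,a_j)\ll H$ for $i\ne j$. Reading indices modulo $5$, we deduce from Lemma \ref{lemma3.2} that when $N/H$ is large, one has
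$$\int_\dbT\prod_{i=1}^5|\grf_i|^{2r/5}\le\prod_{i=1}^5\Bigl(\int_\dbT|\grf_i\grf_{i+1}|^r\Bigr)^{1/5}\ll N^{-1}.$$
Thus (\ref{5.1}) holds with $\omega=9/10$.

The Euler factor of $\grS_\sigma$ at $2$ is $1+(-1)^{n+a_1+\ldots+a_s}=2$, and that at an odd prime $p$ is at least $1-(p-1)^{-2}$. Hence $\grS_\sigma\gg1$. The theorem now follows from Lemma \ref{lemma5.1}, (\ref{5.4}) and (\ref{5.5}), with $N$ chosen as in \S7.
\end{proof}

We close with the examples promised in the introduction. First let $a<b$ be coprime, and let $\bfa$ consist of $t$ copies of each. Then $\bfa$ is $t$-primitive, and $F_k(\bfa)\ge F(a,b)>ab=a_ta_s$. Thus Theorem \ref{theorem1.2} is sharp. If the copies of $b$ are replaced by $-b$, then any positive solution with $n=0$ satisfies $\sum|a_i|x_i^k\ge2ab$, so Theorem \ref{theorem1.4} is sharp as well.

Next let $D$ be a large multiple of $s!$, and put $a_i=D+i\cdot s!+1$ and $c=s\cdot s!+1$. These coefficients are pairwise coprime. If $n=\sum a_iz_i\le D^2/(2c)$ with $z_i\ge1$, then $\sum z_i\le D/(2c)$, and so $n$ is congruent modulo $D$ to an integer in $[1,D/2]$. There are consequently integers of order $D^2$, and of either parity, having no such representation. This shows that the bounds of Corollary \ref{corollary1.3} and Theorem \ref{theorem8.1} cannot be improved.

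Finally, suppose that $t<k$, and let $\bfa$ consist of $t$ ones together with $s-t\ge1$ copies of a large prime $p$. Then $\bfa$ is $t$-primitive and $a_ta_s=p$. For fixed $K$, the integers up to $Kp$ represented by the form (\ref{1.1}) lie in at most $(Kp)^{t/k}$ classes modulo $p$. Hence $F_k(\bfa)/p\to\infty$, and the conclusion of Theorem \ref{theorem1.2} fails.

\begin{thebibliography}{99}
\bibitem{Bak1967} A. Baker, \emph{On some Diophantine inequalities involving primes}, J. Reine Angew. Math. \textbf{228} (1967), 166--181.

\bibitem{Bou2017} J. Bourgain, \emph{On the Vinogradov mean value}, Proc. Steklov Inst. Math. \textbf{296} (2017), 30--40.

\bibitem{BDG2016} J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. (2) \textbf{184} (2016), 633--682.

\bibitem{Bra1942} A. Brauer, \emph{On a problem of partitions}, Amer. J. Math. \textbf{64} (1942), 299--312.

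\bibitem{BD2008} T. D. Browning and R. Dietmann, \emph{On the representation of integers by quadratic forms}, Proc. London Math. Soc. (3) \textbf{96} (2008), 389--416.

\bibitem{BD2014} J. Br\"udern and R. Dietmann, \emph{Random Diophantine equations, I}, Adv. Math. \textbf{256} (2014), 18--45.

\bibitem{Cas1955} J. W. S. Cassels, \emph{Bounds for the least solutions of homogeneous quadratic equations}, Proc. Cambridge Philos. Soc. \textbf{51} (1955), 262--264.

\bibitem{CD2026} S. Chow and R. Dietmann, \emph{A linear bound in Waring's problem}, preprint, arXiv:2611.29821.

\bibitem{DW2026} M. Davidson and T. D. Wooley, \emph{Efficient differencing and linear bounds in the Waring--Siegel problem}, preprint, arXiv:2611.38310.

\bibitem{Fin1992} H. Finner, \emph{A generalization of H\"older's inequality and some probability inequalities}, Ann. Probab. \textbf{20} (1992), 1893--1901.

\bibitem{Hua1965} L.-K. Hua, \emph{Additive theory of prime numbers}, American Mathematical Society, Providence, RI, 1965.

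\bibitem{LT1989} M.-C. Liu and K.-M. Tsang, \emph{Small prime solutions of linear equations}, Th\'eorie des nombres (Quebec, 1987), de Gruyter, Berlin, 1989, pp. 595--624.

\bibitem{Pit1971} J. Pitman, \emph{Bounds for solutions of diagonal equations}, Acta Arith. \textbf{19} (1971), 223--247.

\bibitem{Sch1979} W. M. Schmidt, \emph{Small zeros of additive forms in many variables}, Trans. Amer. Math. Soc. \textbf{248} (1979), 121--133.

\bibitem{Vau1997} R. C. Vaughan, \emph{The Hardy-Littlewood method}, 2nd edition, Cambridge University Press, Cambridge, 1997.

\bibitem{Woo2019} T. D. Wooley, \emph{Nested efficient congruencing and relatives of Vinogradov's mean value theorem}, Proc. London Math. Soc. (3) \textbf{118} (2019), 942--1016.
\end{thebibliography}
\end{document}
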